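\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ann}{\mathfrak{a}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\fg}{\textup{\textbf{(fg)}}}
\newcommand{\Fg}{\textup{\textbf{(Fg)}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

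\begin{document}

\title[Symmetric tensor categories and finite generation]
{Finite symmetric tensor categories and finite generation of cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the finite generation conjecture of Etingof and Ostrik for all
finite symmetric tensor categories over an algebraically closed field.
No fibre functor is assumed. The main step is a splitting theorem for
derived Frobenius twists, which supplies enough central elements in the
Yoneda algebra. It follows that the finite dimensional algebras underlying
these categories have a theory of support via Hochschild cohomology.
\end{abstract}

\maketitle

\section*{Introduction}

A useful theory of support varieties rests on finite generation of
cohomology. A finite tensor category $\C$ with unit $\one$ is said to
satisfy \fg\ if $H^*(\C)=\Ext^*_\C(\one,\one)$ is a finitely generated
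algebra and $\Ext^*_\C(\one,M)$ is a finitely generated $H^*(\C)$-module
for every object $M$. Etingof and Ostrik conjectured that this always holds
\cite[Conjecture 2.18]{EO}. By a theorem of Bergh \cite{Be}, it is
equivalent to the condition \Fg\ of \cite{EHSST,ES} on the Hochschild
cohomology of the endomorphism algebra of a projective generator.

Erdmann and Solberg \cite{ES} verify \Fg\ for Koszul algebras without
computing a cohomology ring. They exhibit a few elements in the graded
centre of the Yoneda algebra, and prove that the Yoneda algebra is a finite
module over the subalgebra these generate. Koszulity serves to lift such
elements to cohomology \cite{BGSS}. Our proof for symmetric
tensor categories also yields such central elements. They are entries of matrices of
cohomology classes imported from a general linear group by means of a formality
theorem. The outcome is as follows.

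\begin{theorem}
Every finite symmetric tensor category over an algebraically closed field
satisfies \fg.
\end{theorem}

In characteristic zero this is a known consequence of Deligne's
classification \cite{De2}. In characteristic $p$ it was known for the
representations of (i) finite groups \cite{Ev}, (ii) finite group schemes
\cite{FS} and (iii) finite supergroup schemes \cite{Dr}, and (iv) for the
categories $\Ver_{p^n}$ \cite{BE}. It is conjectured in \cite{BEO} that every
finite symmetric tensor category admits a symmetric tensor functor to some
$\Ver_{p^n}$. We do not use that conjecture. As far as we know, the theorem
is new even for categories fibred over $\Ver_p$ with $p\geq5$. We rely on
(i) and (ii), but not on (iii) or (iv). For results on categories that are
not symmetric, see \cite{MPSW,AAPW,NP}.

The proof goes as follows. A projective object $X$ of $\C$ gives a tensor
triangulated functor $\Phi\colon D^b(\Rep\GL_N)\to D^b(\C)$ that sends the
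natural module $V$ to $X$. The image of a high Frobenius twist $V^{(r)}$ is
a complex, usually with cohomology in several degrees. After a finite group
has been removed from $\C$, this complex is a direct sum of shifted
invertible objects. Classes with coefficients in Frobenius twists therefore
break up into scalar classes. Those coming from equations for the support
variety of $V$ are the ones we need.

Several ideas are borrowed. The alternating powers of
Section~\ref{sec:functor} come from \cite{CEO}, and the use of Steinberg
modules to obtain exactness comes from \cite{CEH}. The last step of the
splitting theorem is a variant of Deligne's Lefschetz criterion \cite{De1}.

\section{Background and first reductions}\label{sec:background}

From now on $k$ is an algebraically closed field and $\C$ is a finite
symmetric tensor category over $k$, in the sense of \cite{EGNO}. If $k$ has
characteristic zero, then $\C$ consists of representations of a finite
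supergroup $\Gamma\ltimes W$, with $\Gamma$ a finite group and $W$ purely odd
\cite{De2}. The cohomology is then computed by taking $\Gamma$-invariants in
the cohomology of the exterior algebra on $W$, and \fg\ holds. So we assume
that $k$ has characteristic $p>0$.

In a tensor triangulated category, $\langle A\rangle$ denotes the thick
tensor ideal generated by $A$. For a morphism $\alpha$, the objects $A$ with
$\alpha^{\otimes t}\otimes A=0$ for some $t$ form a thick tensor ideal
\cite[Proposition 2.12]{Ba}. Given morphisms $z_i\colon\one[-d_i]\to\one$
with $d_i$ positive and even, put
\[K(z_1,\dots,z_l)=\cone(z_1)\otimes\dots\otimes\cone(z_l).\]
Each $z_i^2$ acts as zero on this object. An object of $D^b(\C)$ is
\emph{perfect} if it is isomorphic to a bounded complex of projectives. The
perfect objects form a thick tensor ideal.

\begin{lem}\label{lem:koszul}
If $K(z_1,\dots,z_l)$ is perfect for some homogeneous $z_i\in H^*(\C)$ of
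positive even degrees, then $\C$ satisfies \fg.
\end{lem}
\begin{proof}
For $M$ in $\C$ let $E_i=\bigoplus_n\Hom(K(z_1,\dots,z_i),M[n])$. This is a
graded $k[z_1,\dots,z_l]$-module that is bounded below, and $E_l$ is finite
dimensional. The quotient $E_{i-1}/z_iE_{i-1}$ embeds in a shift of $E_i$.
By descending induction and the graded Nakayama lemma, every $E_i$ is
finitely generated. In particular, so is $E_0=\Ext^*_\C(\one,M)$.
\end{proof}

Suppose that $\Rep\Gamma$ is a symmetric tensor subcategory of $\C$, where
$\Gamma$ is a finite group. The modules in $\C$ over the algebra of functions
on $\Gamma$ form a finite symmetric tensor category $\C_\Gamma$. The group
acts on it, and $\C$ is the category of equivariant objects
\cite[\S8.23]{EGNO}. The forgetful functor $U\colon\C\to\C_\Gamma$ is an
exact symmetric monoidal functor. It preserves projectives and restricts to
the usual fibre functor on $\Rep\Gamma$. The next lemma is the norm argument
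of Evens.

\begin{lem}\label{lem:evens}
If $\C_\Gamma$ satisfies \fg, then so does $\C$.
\end{lem}
\begin{proof}
Represent $z\in H^d(\C_\Gamma)$, with $d$ positive and even, by a chain map
$P\to\one[d]$ from a projective resolution of $\one$. The symmetry makes
$\bigotimes_{\gamma\in\Gamma}\gamma(P)$ an equivariant resolution of $\one$,
with an equivariant map to $\one[d|\Gamma|]$. This gives a class in $H^*(\C)$
that restricts to $\prod_\gamma\gamma(z)$.

By prime avoidance, the only homogeneous prime of $H^{\ev}(\C_\Gamma)$
containing all these products is the irrelevant ideal. Hence $H^*(\C_\Gamma)$
is finite over a finitely generated graded subalgebra $A$ of $H^{\ev}(\C)$.
For $M$ in $\C$ there is a spectral sequence of
$H^*(\Gamma,k)\otimes A$-modules
\[H^a(\Gamma,\Ext^b_{\C_\Gamma}(\one,UM))\Longrightarrow
\Ext^{a+b}_\C(\one,M).\]
Its second page is a Noetherian module by \cite[Theorem 6.1]{Ev}, and
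therefore so is its abutment.
\end{proof}

We next recall what is needed about $G=\GL_N$; see \cite[Part II]{Ja} and
\cite{Do}. Modules are finite dimensional unless stated otherwise. Write
$D^b(G)=D^b(\Rep G)$ and $\gl=V\otimes V^*$. A \emph{tensor module} is a finite
direct sum of modules $V^{\otimes a}\otimes(V^*)^{\otimes b}$.
\begin{enumerate}
\item[(T1)] The tilting modules are the summands of sums of tensor products
of the $\Lambda^iV$ and $\det^{-1}$. The functor $K^b(\Tilt G)\to D^b(G)$ is
a symmetric monoidal equivalence.
\item[(T2)] A module $M$ with a good filtration has a resolution
$0\to T_n\to\dots\to T_0\to M\to0$ by tilting modules. Every symmetric power
$S^n(\gl^*)$ has a good filtration.
\item[(T3)] The Steinberg module $\St_t$ is tilting, with character
$\prod_{i<j}(x_i^{p^t}-x_j^{p^t})/(x_i-x_j)$. For each $M$, the module
$M\otimes\St_t$ is tilting when $t\gg0$.
\end{enumerate}
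By (T3), a short exact sequence splits after tensoring with $\St_t$ for
$t\gg0$. Since $M$ embeds in $M\otimes\St_t\otimes\St_t^*$, every module is a
submodule of a tensor module, and dually a quotient of one.

Let $F$ raise the entries of a matrix to the $p$-th power. Let $M^{(r)}$ be
the pullback of $M$ along $F^r\colon G\to G$, and let $G_r$ be the kernel of
$F^r$. Every simple $G_r$-module extends to $G$. Induction $\Ind$ from $G_r$
to $G$ is exact, $\Ind k=k[G]^{(r)}$, and for a $G$-module $A$ we have the
tensor identity $\Ind(A\otimes B)\cong A\otimes\Ind B$.

Put $R=H^{\ev}(G_r,k)$, a finitely generated algebra by \cite{FS}. For a
$G_r$-module $B$ let $\ann(B)=\{f\in R\mid f\otimes B=0\}$. Friedlander and
Suslin also construct morphisms in $D^b(G)$
\[\varepsilon_l\colon V^{(r)}\to V^{(r)}[2p^l],\qquad 0\leq l<r,\]
denoted $e_{l+1}^{(r-l-1)}$ in \cite{FS}. On $G_r$ the module $V^{(r)}$ is
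trivial, so $\varepsilon_l$ restricts to an $N\times N$ matrix over $R$.
We use the following two results.

\begin{thm}[{\cite[Theorem 6.3]{FP}, \cite{BIKP}}]\label{thm:ideals}
Let $B$ be a non-zero $G_r$-module, and let $f_1,\dots,f_m$ be homogeneous
generators of $\ann(B)$. Then $K(f_1^s,\dots,f_m^s)$ lies in
$\langle B\rangle\subseteq D^b(G_r)$ for all $s\geq1$.
\end{thm}
Indeed, the two objects have the same support, and supports classify the
thick tensor ideals of the stable category. The ideal $\langle B\rangle$
contains the projectives, because a projective $P$ is a summand of
$P\otimes B\otimes B^*$.

\begin{thm}[{\cite[\S1 and Theorem 5.2]{SFB1}, \cite[Theorem 5.2]{SFB2}}]
\label{thm:sfb}
Let $\theta\colon R\to k$ be a $k$-algebra homomorphism. There are commuting
matrices $\alpha_0,\dots,\alpha_{r-1}$ with $\alpha_l^p=0$ such that the
following hold.
\begin{enumerate}
\item[(a)] Let $E$ be the image of the homomorphism
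$\mathbb{G}_{a(r)}\to G_r$ given by $s\mapsto\prod_l\exp(s^{p^l}\alpha_l)$.
Then $\theta$ factors through the restriction $R\to H^{\ev}(E,k)$.
\item[(b)] Applying $\theta$ to the entries of $\varepsilon_l$ gives
$F^r(\alpha_l)$, up to a non-zero scalar.
\end{enumerate}
\end{thm}

\section{The functor attached to an object}\label{sec:functor}

Here we connect $\C$ with a general linear group. For a composition $\lambda$
of $d$, let $a_\lambda=\sum_{w\in S_\lambda}\operatorname{sgn}(w)w\in kS_d$, and
let $A^\lambda X$ be the image of $a_\lambda$ on $X^{\otimes d}$. We write
$a_d$ and $A^dX$ when $\lambda=(d)$. Note that $A^dV\cong\Lambda^dV$.

\begin{prop}\label{prop:functor}
Let $X$ be a non-zero object of $\C$. For some $N\geq1$ there is a $k$-linear
symmetric monoidal functor $\Phi\colon\Tilt\GL_N\to\C$ with $\Phi V=X$.
\end{prop}
\begin{proof}
We first show, as in \cite{CEO}, that $A^dX=0$ for some $d$. Let $P$ be the
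sum of the projective covers of the simple objects. The $kS_d$-module
$W=\Hom(P,X^{\otimes d})$ has dimension at most $\FP(X)^d$. If $A^dX\neq0$,
then $a_dW\neq0$. Since $a_d$ spans the socle of the projective cover of the
sign module, that projective embeds in $W$. Its dimension equals that of the
projective cover of the trivial module.

Take $b=p^n-1$ and $d=bc$. The Specht module $S^{(b^c)}$ has a trivial
submodule \cite[Theorem 24.4]{Jm}, so Brauer reciprocity gives
$\dim W\geq\dim S^{(b^c)}$. By the hook formula,
$(\dim S^{(b^c)})^{1/d}$ tends to $c$ as $n\to\infty$. For $c>\FP(X)$ and large
$n$ this is a contradiction. We may thus let $N$ be maximal with $A^NX\neq0$.

Let $\mathcal{W}$ be the Schur category. Its objects are compositions, and
for compositions $\lambda,\mu$ of $d$ the morphisms are the $kS_d$-linear maps
$a_\lambda kS_d\to a_\mu kS_d$. It is symmetric monoidal under concatenation.
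As $kS_d$ is selfinjective, each morphism is left multiplication by some
$z\in kS_d$, and $z$ maps $A^\lambda X$ into $A^\mu X$. The tensor product of
$\C$ is exact, so $\lambda\mapsto A^\lambda X$ is a symmetric monoidal functor
$\mathcal{W}\to\C$.

By \cite[Theorem 4.14]{BEEO}, the corresponding functor for the natural
module $V$ of $\GL_N$ is full, and its kernel is the tensor ideal generated by
the objects $(d)$ with $d>N$. It identifies the category of polynomial tilting
modules with the additive Karoubi envelope of the quotient. We therefore
obtain $\Phi$ on polynomial tilting modules.

The object $D=A^NX=\Phi(\det)$ is non-zero, and the symmetry of $D\otimes D$ is
the identity. Dualizing one factor in this equality shows that the identity
of $D\otimes D^*$ factors through $\one$. So $D$ is invertible, and $\Phi$
extends to all tilting modules by inverting $\det$.
\end{proof}

Fix a non-zero \emph{projective} object $X$, and put $G=\GL_N$. By (T1) we get
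a symmetric monoidal triangulated functor $\Phi\colon D^b(G)\to D^b(\C)$. By (T2),
\begin{equation}\label{eq:good}
H^j(\Phi S^n(\gl^*))=0\qquad\text{for all $j>0$ and $n\geq0$.}
\end{equation}

\section{High Frobenius twists}\label{sec:twists}

The functor $\Phi$ need not send modules to objects of $\C$. In this section
we determine the cohomology objects of $\Phi M^{(r)}$ for large $r$.

If $p$ is odd, we replace $\C$ by $\C\boxtimes\mathrm{sVec}$ and let $\psi$ be
the odd line. This is harmless, as $\C$ is a sum of blocks of the new
category. If $p=2$, we put $\psi=\one$. In both cases we identify
$\psi\otimes\psi$ with $\one$. For $A$ in $D^b(G)$ define
\[H(A)=\bigoplus_jH^j(\Phi A)\otimes\psi^j.\]
By the K\"unneth formula $H$ is a symmetric monoidal functor to $\C$, the
powers of $\psi$ absorbing the Koszul signs. It sends triangles to long exact
sequences, and $H(A[2])=H(A)$.

\begin{prop}\label{prop:exact}
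For $r\gg0$, the functor $M\mapsto H(M^{(r)})$ from $\Rep G$ to $\C$ is exact.
\end{prop}
\begin{proof}
The map $[A]\mapsto\sum_j(-1)^j\FP H^j(\Phi A)$ is a ring homomorphism from
$K_0(\Rep G)=\mathbb{Z}[x_1^{\pm1},\dots,x_N^{\pm1}]^{S_N}$ to $\mathbb{R}$. It
is therefore evaluation at some point $(x_1,\dots,x_N)$ of
$(\mathbb{C}^\times)^N$. Put $y_i=x_i^{p^r}$. For large $r$, none of the ratios
$y_i/y_j$ is a non-trivial root of unity of $p$-power order. By (T3) the value
on $\St_t^{(r)}$ is then
\[\prod_{i<j}\ \sum_{a=0}^{p^t-1}y_i^a\,y_j^{p^t-1-a}\neq0.\]
So $H(\St_t^{(r)})\neq0$ for every $t$.

A short exact sequence of $G$-modules splits after tensoring with some
$\St_t$. Hence the connecting morphism for its $r$-th twist vanishes after
tensoring with $H(\St_t^{(r)})$. Tensoring with a non-zero object of $\C$ is
faithful, so the connecting morphism is zero.
\end{proof}

By a theorem of Bezrukavnikov \cite[Proposition 1]{Bz}, see also \cite{CEO2},
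an exact symmetric monoidal functor $\Rep G\to\C$ is isomorphic to restriction
to a closed subgroup scheme $\Gamma$, followed by an embedding of $\Rep\Gamma$
as a tensor subcategory of $\C$. We apply this to the functor in
Proposition~\ref{prop:exact}. As $\C$ is finite, so is $\Gamma$. Replacing $r$ by
$r+s$ replaces $\Gamma$ by its image under $F^s$, which is reduced for large
$s$. So we may take $\Gamma$ to be a finite group.

By Lemma~\ref{lem:evens} we may now replace $\C$, $\Phi$, $X$ and $\psi$ by
$\C_\Gamma$, $U\Phi$, $UX$ and $U\psi$. Then $X=\Phi V$ is still non-zero and
projective, and \eqref{eq:good} still holds. In addition there is an isomorphism
of symmetric monoidal functors
\begin{equation}\label{eq:trivial}
H(M^{(r)})\cong M\otimes\one,\qquad M\in\Rep G.
\end{equation}
We fix this $r\geq1$ and use \eqref{eq:trivial} as an identification. The
cohomological degree gives every $G$-module a vector space grading
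$M=\bigoplus_jM_j$, compatible with tensor products and duals, such that
$H^j(\Phi M^{(r)})=M_j\otimes\psi^j$. In particular, a matrix in $\gl_j$ maps
$V_b$ into $V_{b+j}$.

\section{The splitting theorem}\label{sec:split}

Our goal in this section is to prove that $Y=\Phi V^{(r)}$ is the direct sum
of its shifted cohomology objects. The morphisms
$\Phi\varepsilon_l\colon Y\to Y[2p^l]$ induce matrices
$\Theta_l=H(\varepsilon_l)$ in $\gl_{2p^l}$. They will act as a family of
Lefschetz operators.

\begin{prop}\label{prop:lefschetz}
If $j>0$, then no non-zero matrix in $\gl_{-j}$ commutes with all of
$\Theta_0,\dots,\Theta_{r-1}$.
\end{prop}
\begin{proof}
\emph{Step 1: a functor on $D^b(G_r)$.} For a bounded complex $A$ of possibly
infinite dimensional $G$-modules, let $H(A)$ be the colimit of $H(A')$ over the
finite dimensional subcomplexes $A'$. This is an ind-object of $\C$. Short
exact sequences of such complexes, and acyclic such complexes, are filtered
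unions of finite dimensional ones. So the extended functor is again
homological on the bounded derived category, and it is again monoidal.

For $B$ in $D^b(G_r)$ put $h(B)=H(\Ind B)$. This functor is homological. The
products $\Ind B\otimes\Ind B'\to\Ind(B\otimes B')$ make it lax symmetric
monoidal. By \eqref{eq:trivial}, $h(k)$ is the algebra $O\otimes\one$, where
$O=k[G]$. Thus $O$ acts naturally on every $h(B)$. Let $\m\subset O$ be the
maximal ideal of the identity element, and put $\bar h(B)=h(B)/\m h(B)$.

For $A$ in $D^b(G)$, the tensor identity gives natural isomorphisms
\begin{equation}\label{eq:proj}
h(A\otimes B)\cong H(A)\otimes h(B),\qquad \bar h(A)\cong H(A).
\end{equation}
For $A=M^{(r)}$ we now have two identifications of $\bar h(A)$ with
$M\otimes\one$. One comes from \eqref{eq:proj} and \eqref{eq:trivial}, and the
other from the fact that $G_r$ acts trivially on $A$. They agree. Indeed, on
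$h(A)$ they differ by the tensor identity automorphism of $M\otimes O$, which
is the identity modulo $\m$.

\emph{Step 2: a thick ideal and a point.} The restrictions of $G$-modules
generate $D^b(G_r)$ as a thick subcategory. Let $P$ be a projective generator
of $\C$. By \eqref{eq:proj}, the $O$-module $\Hom(P,h(B))$ is then finitely
generated for every $B$. By Nakayama's lemma, $\bar h(B)=0$ if and only if
$h(B)_\m=0$. The objects with this property form a thick subcategory
$\mathcal{K}$. By \eqref{eq:proj} it is closed under tensoring with $G$-modules,
so it is a tensor ideal. It does not contain $k$.

A homogeneous $f\in R$ induces an $O$-linear endomorphism of $h(k)$, which is
multiplication by some $\tilde f\in O$. By naturality of the products,
$f\otimes B$ induces multiplication by $\tilde f$ on $h(B)$. Define a
$k$-algebra homomorphism $\theta\colon R\to k$ by $\theta(f)=\tilde f(1)$. By
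the end of Step 1, applying $\theta$ to the entries of $\varepsilon_l$ gives
$\Theta_l$.

The object $h(B)/\tilde fh(B)$ embeds in $h(\cone(f)\otimes B)$. So if
$\theta(f)=0$ and $B\notin\mathcal{K}$, then
$\cone(f)\otimes B\notin\mathcal{K}$. Now let $Z$ be a non-zero $G_r$-module
with $\theta(\ann(Z))=0$, and let $f_1,\dots,f_m$ be homogeneous generators of
$\ann(Z)$. Then $K(f_1,\dots,f_m)\notin\mathcal{K}$, and
Theorem~\ref{thm:ideals} gives
\begin{equation}\label{eq:nonzero}
\bar h(Z)\neq0.
\end{equation}

\emph{Step 3: the contradiction.} Suppose that a non-zero matrix in $\gl_{-j}$
commutes with all $\Theta_l$, and write it as $F^r(\nu)$. Take $\alpha_l$ and $E$
as in Theorem~\ref{thm:sfb} for the point $\theta$. By part (b) of that theorem,
$\nu$ commutes with all $\alpha_l$. Hence $E$ centralizes $\nu$.

Let $Z=k[G_r/E]$. Since $H^*(G_r,Z)=H^*(E,k)$, every element of $\ann(Z)$
restricts to zero on $E$. So $\theta(\ann(Z))=0$ by part (a), and
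\eqref{eq:nonzero} holds.

Choose $\varphi\in(\gl^*)_j$ with $\varphi(F^r(\nu))=1$. Composing linear forms
with $F^r$ gives a map of $G$-modules
$\iota\colon(\gl^*)^{(r)}\to S^{p^r}(\gl^*)$. The orbit map
$g\mapsto g\nu g^{-1}$ gives a map of $G_r$-algebras $k[\gl]\to Z$. The function
$\iota(\varphi)$ is $G_r$-invariant and takes the value $1$ at $\nu$, so it maps
to $1\in Z$. The unit of $Z$ therefore factors as
\[k\xrightarrow{\ \varphi\ }(\gl^*)^{(r)}\xrightarrow{\ \iota\ }
S^{p^r}(\gl^*)\longrightarrow Z.\]
Apply $\bar h$. By Step 1, the first map becomes
$\varphi\colon\one\to\gl^*\otimes\one$ and the second becomes $H(\iota)$. As
$\varphi$ has degree $j>0$, their composite is zero by \eqref{eq:good}. So the
unit of the algebra $\bar h(Z)$ is zero, contradicting \eqref{eq:nonzero}.
\end{proof}

\begin{thm}\label{thm:split}
In $D^b(\C)$ we have $Y\cong\bigoplus_bV_b\otimes\psi^b[-b]$.
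\end{thm}
\begin{proof}
For $A$ in $D^b(\C)$, the truncations of $Y$ give a spectral sequence
\[E_2^{a,b}(A)=\Hom(A,\psi^b[a])\otimes V_b\Longrightarrow\Hom(A,Y[a+b]),\]
natural in $A$ and in $Y$. We show by induction on $s\geq2$ that $d_s=0$ for all
$A$. By the inductive hypothesis $E_s=E_2$. Consider $d_s$ on
$V_b=E_2^{0,b}(\psi^b)$, which is a linear map
\[V_b\longrightarrow\Ext^s_\C(\psi^b,\psi^{b+1-s})\otimes V_{b+1-s}.\]
The Ext group depends only on the parity of $b$. Fix a parity and a linear form
on this group. These maps then combine to a matrix in $\gl_{1-s}$, which we take
to be zero on the $V_b$ of the other parity.

The morphisms $\Phi\varepsilon_l$ have even degree. By naturality in $Y$, our
matrix commutes with every $\Theta_l$, so it is zero by
Proposition~\ref{prop:lefschetz}. Thus $d_s$ vanishes on $E_2^{0,b}(\psi^b)$ for
all $b$. The space $E_2^{a,b}(A)$ is spanned by pullbacks of elements of
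$E_2^{0,b}(\psi^b)$ along morphisms $A\to\psi^b[a]$. Hence $d_s=0$ in general.

It follows that for each $b$ there is a morphism
$V_b\otimes\psi^b[-b]\to Y$ inducing the identity on $H^b$. The sum of these
morphisms is an isomorphism.
\end{proof}

\section{Central classes and finite generation}\label{sec:fg}

We now produce classes to which Lemma~\ref{lem:koszul} applies. By
Theorem~\ref{thm:split}, if $Q$ is a tensor module, then $\Phi Q^{(r)}$ is a
direct sum of shifts of $\one$ and $\psi$. This first allows us to transfer
relations from $G_r$ to $\C$.

\begin{lem}\label{lem:transfer}
If a morphism $\alpha\colon A\to B$ in $D^b(G)$ restricts to zero in $D^b(G_r)$,
then $\Phi\alpha=0$.
\end{lem}
\begin{proof}
By adjunction and the tensor identity, the composite
$A\to B\to B\otimes k[G]^{(r)}$ is zero. Rational cohomology commutes with
filtered unions. So $A\to B\to B\otimes M^{(r)}$ is zero for some finite
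dimensional submodule $M$ of $k[G]$ containing $k$. Embed $M$ in a tensor module
$Q$. Then $A\to B\to B\otimes Q^{(r)}$ is zero as well.

By \eqref{eq:trivial}, the morphism $\one\to\Phi Q^{(r)}$ is injective on
cohomology. Its target is a sum of shifts of $\one$ and $\psi$, so one of its
components is an automorphism of $\one$. It is therefore a split monomorphism,
and so is $\Phi B\to\Phi B\otimes\Phi Q^{(r)}$. Hence $\Phi\alpha=0$.
\end{proof}

\begin{prop}\label{prop:classes}
There are homogeneous $z_1,\dots,z_l\in H^*(\C)$ of positive even degrees such
that $K(z_1,\dots,z_l)$ is perfect.
\end{prop}
\begin{proof}
Let $f_1,\dots,f_m$ be homogeneous generators of $\ann(V)\subset R$, of positive
degrees $d_i$. We allow $f_i=0$, so that $m\geq1$. The ideal $\ann(V)$ is stable
under conjugation by $G(k)$, because $V$ is a $G$-module.

\emph{The classes.} Since $H^*(G_r,k)=H^*(G,k[G]^{(r)})$, the class $f_i$ comes
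from $H^{d_i}(G,M_i^{(r)})$ for a finite dimensional submodule $M_i$ of $k[G]$.
View this lift as a morphism $(M_i^*)^{(r)}[-d_i]\to k$. Its restriction to $G_r$
is a $G(k)$-equivariant linear map $(M_i^*)^{(r)}\to R$ that sends evaluation at
the identity to $f_i$. The translates of this evaluation span $M_i^*$, so the
image lies in $\ann(V)$. Choose tensor modules $Q_i$ surjecting onto $M_i^*$. We
obtain a morphism in $D^b(G)$
\[\xi\colon W=\bigoplus_iQ_i^{(r)}[-d_i]\longrightarrow k.\]
On $G_r$ we have $\xi\otimes V=0$, and every $f_i$ factors through $\xi$.

The object $\Phi W$ is a sum of objects $\psi^e[-a]$. Let $g_1,\dots,g_l$ be the
non-zero components $\psi^e[-a]\to\one$ of $\Phi\xi$. By Lemma~\ref{lem:transfer}
we have $\Phi\xi\otimes X=0$, so no $g_j$ is an isomorphism. As $\one$ and $\psi$
are simple, each $g_j$ has degree $a>0$. Put
\[z_j=g_j\otimes g_j\in H^{2a}(\C),\qquad K=K(z_1,\dots,z_l).\]

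\emph{Perfection of $K$.} Each $g_j^{\otimes4}$ acts as zero on $K$. Hence
$K\otimes(\Phi\xi)^{\otimes s}=0$ for $s=3l+1$. Let $c\colon k\to C$ be the map
to the cone of $\xi^{\otimes s}$. Then $K\otimes\Phi c$ is a split monomorphism,
and consequently so is $K\otimes\Phi c^{\otimes m}$.

On $G_r$ we have $c\circ f_i^s=0$, so $c$ factors through $k\to\cone(f_i^s)$ for
each $i$. Thus $c^{\otimes m}$ factors through $K'=K(f_1^s,\dots,f_m^s)$, which lies
in $\langle V\rangle$ by Theorem~\ref{thm:ideals}.

Complete the coevaluation to a triangle
$I\xrightarrow{\eta}k\to V\otimes V^*\to I[1]$ in $D^b(G)$. The map
$V\to V\otimes V^*\otimes V$ is a split monomorphism, so $\eta\otimes V=0$. It
follows that $\eta^{\otimes t}\otimes K'=0$ for some $t$. Therefore
$c^{\otimes m}\circ\eta^{\otimes t}$ restricts to zero on $G_r$, and
Lemma~\ref{lem:transfer} gives
\[(K\otimes\Phi c^{\otimes m})\circ(K\otimes\Phi\eta^{\otimes t})=0.\]
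The left factor is a split monomorphism, so $K\otimes\Phi\eta^{\otimes t}=0$.
Hence $K$ is a direct summand of $K\otimes\cone(\Phi\eta^{\otimes t})$. By the
octahedral axiom this object lies in the thick tensor ideal generated by
$\cone(\Phi\eta)=X\otimes X^*$. Since $X$ is projective, $K$ is perfect.
\end{proof}

Proposition~\ref{prop:classes} and Lemma~\ref{lem:koszul} give \fg\ for the
category reached at the end of Section~\ref{sec:twists}. By the reductions made
there, the theorem of the introduction is proved.

\section{Algebras and support varieties}

We finish by stating the result for finite dimensional algebras. Recall that
$\Lambda$, with radical $\mathfrak{r}$, satisfies \Fg\ if its Hochschild
cohomology ring is Noetherian and the Yoneda algebra
$E(\Lambda)=\Ext^*_\Lambda(\Lambda/\mathfrak{r},\Lambda/\mathfrak{r})$ is a finitely
generated module over it.

\begin{cor}
\begin{enumerate}
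\item[(a)] Let $\Lambda$ be a finite dimensional algebra over an algebraically
closed field whose module category admits the structure of a symmetric tensor
category. Then $\Lambda$ satisfies \Fg. The graded centre of $E(\Lambda)$ is
Noetherian, and $E(\Lambda)$ is a finitely generated module over it.
\item[(b)] Let $A$ be a finite dimensional triangular Hopf or quasi-Hopf algebra
over any field $K$. Then $\Ext^*_A(K,K)$ is a finitely generated algebra, and
$\Ext^*_A(K,M)$ is a finitely generated module over it for every finite
dimensional $A$-module $M$.
\end{enumerate}
\end{cor}
\begin{proof}
The first claim in (a) follows from the theorem and the equivalence of \fg\ and
\Fg\ proved in \cite{Be}. The second is then \cite[Theorem 1.3(a)]{ES}. For (b),
extend scalars to an algebraic closure, where the modules form a finite symmetric
tensor category. Cohomology commutes with this extension, and finite generation
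descends.
\end{proof}

\begin{remark}
The symmetry is essential to our argument, since it provides the action of
$S_d$ on $X^{\otimes d}$ from which $\Phi$ is built. We make no claim about the
conjecture of \cite{EO} for braided or general finite tensor categories.
\end{remark}

\begin{thebibliography}{EHSST}

\bibitem[AAPW]{AAPW} N. Andruskiewitsch, I. Angiono, J. Pevtsova, S. Witherspoon,
\emph{Cohomology rings of finite-dimensional pointed Hopf algebras over abelian
groups}, Res. Math. Sci. 9 (2022).

\bibitem[Ba]{Ba} P. Balmer, \emph{Spectra, spectra, spectra -- tensor triangular
spectra versus Zariski spectra of endomorphism rings}, Algebr. Geom. Topol. 10
(2010).

\bibitem[BE]{BE} D. Benson, P. Etingof, \emph{On cohomology in symmetric tensor
categories in prime characteristic}, Homology Homotopy Appl. 24 (2022).

\bibitem[BEO]{BEO} D. Benson, P. Etingof, V. Ostrik, \emph{New incompressible
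symmetric tensor categories in positive characteristic}, Duke Math. J. 172 (2023).

\bibitem[BIKP]{BIKP} D. Benson, S. B. Iyengar, H. Krause, J. Pevtsova,
\emph{Stratification for module categories of finite group schemes}, J. Amer.
Math. Soc. 31 (2018).

\bibitem[Be]{Be} P. A. Bergh, \emph{On the cohomology of finite tensor
categories}, arXiv:2604.20491.

\bibitem[Bz]{Bz} R. Bezrukavnikov, \emph{On tensor categories attached to cells in
affine Weyl groups}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[BEEO]{BEEO} J. Brundan, I. Entova-Aizenbud, P. Etingof, V. Ostrik,
\emph{Semisimplification of the category of tilting modules for $GL_n$}, Adv.
Math. 375 (2020).

\bibitem[BGSS]{BGSS} R.-O. Buchweitz, E. L. Green, N. Snashall, \O. Solberg,
\emph{Multiplicative structures for Koszul algebras}, Q. J. Math. 59 (2008).

\bibitem[CEH]{CEH} K. Coulembier, I. Entova-Aizenbud, T. Heidersdorf,
\emph{Monoidal abelian envelopes and a conjecture of Benson and Etingof}, Algebra
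Number Theory 16 (2022).

\bibitem[CEO1]{CEO} K. Coulembier, P. Etingof, V. Ostrik, \emph{On Frobenius exact
symmetric tensor categories}, Ann. of Math. 197 (2023).

\bibitem[CEO2]{CEO2} K. Coulembier, P. Etingof, V. Ostrik, \emph{Incompressible
tensor categories}, Adv. Math. 457 (2024).

\bibitem[De1]{De1} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de
d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[De2]{De2} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2
(2002).

\bibitem[Do]{Do} S. Donkin, \emph{On tilting modules for algebraic groups}, Math.
Z. 212 (1993).

\bibitem[Dr]{Dr} C. M. Drupieski, \emph{Cohomological finite-generation for finite
supergroup schemes}, Adv. Math. 288 (2016).

\bibitem[EHSST]{EHSST} K. Erdmann, M. Holloway, N. Snashall, \O. Solberg,
R. Taillefer, \emph{Support varieties for selfinjective algebras}, $K$-Theory 33
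(2004).

\bibitem[ES]{ES} K. Erdmann, \O. Solberg, \emph{Radical cube zero weakly symmetric
algebras and support varieties}, J. Pure Appl. Algebra 215 (2011).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor
categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem[EO]{EO} P. Etingof, V. Ostrik, \emph{Finite tensor categories}, Mosc.
Math. J. 4 (2004).

\bibitem[Ev]{Ev} L. Evens, \emph{The cohomology ring of a finite group}, Trans.
Amer. Math. Soc. 101 (1961).

\bibitem[FP]{FP} E. M. Friedlander, J. Pevtsova, \emph{$\Pi$-supports for modules
for finite group schemes}, Duke Math. J. 139 (2007).

\bibitem[FS]{FS} E. M. Friedlander, A. Suslin, \emph{Cohomology of finite group
schemes over a field}, Invent. Math. 127 (1997).

\bibitem[Jm]{Jm} G. D. James, \emph{The representation theory of the symmetric
groups}, Lecture Notes in Math. 682, Springer, 1978.

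\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second
edition, Amer. Math. Soc., 2003.

\bibitem[MPSW]{MPSW} M. Mastnak, J. Pevtsova, P. Schauenburg, S. Witherspoon,
\emph{Cohomology of finite-dimensional pointed Hopf algebras}, Proc. Lond. Math.
Soc. 100 (2010).

\bibitem[NP]{NP} C. Negron, J. Plavnik, \emph{Cohomology of finite tensor
categories: duality and Drinfeld centers}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[SFB1]{SFB1} A. Suslin, E. M. Friedlander, C. P. Bendel,
\emph{Infinitesimal $1$-parameter subgroups and cohomology}, J. Amer. Math. Soc. 10
(1997).

\bibitem[SFB2]{SFB2} A. Suslin, E. M. Friedlander, C. P. Bendel, \emph{Support
varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).

\end{thebibliography}

\end{document}
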